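\documentclass{amsart}
\usepackage{amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\ab}{\overline{\alpha}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\wt}{\widetilde}
\newcommand{\iHom}{\mathcal{H}om}
\newcommand{\iEnd}{\mathcal{E}nd\,}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
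\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{rem}[equation]{Remark}

\title{Flatness and surjectivity of the Sen morphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any $p$-adic field $K$, we prove that the morphism sending a $p$-adic representation of $G_K$ to its Sen polynomial is flat and surjective on every irreducible component of every framed deformation space. There is no restriction on $p$, the dimension or the residual representation. Flatness follows from a finer statement: the deformation ring of any $(\varphi,\Gamma)$-module over the Robba ring is flat over that of its $B_{\dR}^+$-representation. Surjectivity follows from the existence of lifts whose constituents are prescribed up to unramified twist.
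\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an extension of $\Qp$ of finite degree $d$, with absolute Galois group $G_K$. To a continuous representation $\rho:G_K\to\GL_n(\overline{\mathbb Q}_p)$, Sen \cite{Sen80} attaches conjugacy classes of $n\times n$ matrices $\theta_\tau$, one for each embedding $\tau:K\to\overline{\mathbb Q}_p$. They classify the semilinear representation $\Cp\otimes_{\Qp}\rho$, and their eigenvalues generalise the Hodge--Tate weights. Their characteristic polynomials vary analytically with $\rho$ \cite{Sen88,BC08}. So if $\cX_{\rb}$ is the rigid space of lifts of a mod $p$ representation $\rb$, we have the \emph{Sen morphism}
\[
\omega:\cX_{\rb}\to\A:=\textstyle\prod_\tau\mathbb A^n,\qquad \rho\mapsto(\text{characteristic polynomial of }\theta_\tau)_\tau .
\]
For $n=1$, this is essentially the $p$-adic logarithm. For $n>1$ it is a transcendental map with no explicit description, and one would like to know which values it takes and how large its fibres are.

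\subsection{The Sen morphism on deformation spaces}
Our main result answers both questions.

\begin{theorem}[Corollary \ref{c:weights}, Theorem \ref{t:surj}]\label{t:intro-1}
Let $\rb:G_K\to\GL_n(\overline{\F}_p)$ be any continuous representation.
\begin{enumerate}
\item The morphism $\omega:\cX_{\rb}\to\A$ is flat. Its fibres are local complete intersections of pure dimension $n^2+dn(n-1)$.
\item The restriction of $\omega$ to any irreducible component of $\cX_{\rb}$ is surjective on $\overline{\mathbb Q}_p$-points.
\end{enumerate}
\end{theorem}

Thus $\rb$ lifts with arbitrary Sen weights, which need be neither integral, nor distinct, nor small. Each half of the theorem comes from a more precise result, as we now explain.

\subsection{Flatness over the deformations of a $B_{\dR}^+$-representation}
For flatness, we replace $\rho$ by any $(\varphi,\Gamma)$-module $D$ over the Robba ring, and the Sen polynomial by the whole $B_{\dR}^+$-representation $W^+(D)$. Let $R_D$ and $S_D$ be the miniversal deformation rings of $D$ and $W^+(D)$.

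\begin{theorem}[Theorem \ref{t:flat}]\label{t:intro-2}
For every $(\varphi,\Gamma)$-module $D$, the map $S_D\to R_D$ is flat, and its closed fibre is a complete intersection.
\end{theorem}

It follows that $R_D$ is flat over $\A$. Emerton--Gee--Hellmann expect the weight morphism of their analytic stack of $(\varphi,\Gamma)$-modules to be flat \cite[\S5.1]{EGH}, and this proves it on all versal rings. We do not address the separate question of whether their stack is an Artin stack.

\subsection{Lifts with prescribed constituents}
Surjectivity is a consequence of the following lifting theorem.

\begin{theorem}[Theorem \ref{t:lift}]\label{t:intro-3}
Let $\ab_1,\dots,\ab_l$ be the graded pieces of a composition series of $\rb$. Choose any lifts $\alpha_1,\dots,\alpha_l$ to characteristic $0$, no two of which are unramified twists of each other. Then some lift of $\rb$ has a filtration whose graded pieces are unramified twists of $\alpha_1,\dots,\alpha_l$, in this order.
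\end{theorem}

Combining the two theorems lets us prescribe the Sen operators themselves.

\begin{coro}[Corollary \ref{c:operators}]
Let $(C_\tau)_\tau$ be conjugacy classes of $n\times n$ matrices over $\overline{\mathbb Q}_p$. Assume that all $C_\tau$ are regular, or that $\rb$ is semisimple. Then each irreducible component of $\cX_{\rb}$ contains a point with $\theta_\tau\in C_\tau$ for all $\tau$.
\end{coro}

In particular, every semilinear representation on a finite free $\Cp\otimes_{\Qp}E$-module, for $E/\Qp$ finite, comes from a linear one after enlarging $E$. The corollary fails if one drops both assumptions (Remark \ref{r:sharp}).

\subsection{The quadratic estimate}
The difficulty in Theorem \ref{t:intro-2} lies at the points where $\Hom(D,D(1)[1/t])\neq0$. We have to exclude that these fill up a component of a fibre of excess dimension. We do so by proving a stronger statement by induction on the rank: having $r$ independent maps to a fixed simple object $\beta$ imposes at least
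\[
c(r):=r(r+1)/2
\]
conditions. An object with $r$ such maps is an extension of $\beta^r$ by a smaller one. If the latter has $s$ maps to $\beta(1)$, duality produces $rs$ additional extension classes. These are paid for by the $c(s)$ conditions on the smaller object and the $r^2$ automorphisms of $\beta^r$, because
\begin{equation}\label{eq:c}
c(s)-rs+r^2=c(r)+c(s-r)\geq c(r)\qquad\text{for all }r,s\in\Z .
\end{equation}
We carry out this count on tangent spaces at very general points, so that no moduli stack is required. The same count, applied to derivations in characteristic $p$, proves Theorem \ref{t:intro-3}.

\subsection{Comparison to earlier work}
When $D$ comes from a de Rham representation, the closed fibre of $S_D\to R_D$ parametrises its de Rham deformations, whose dimension was computed by Kisin \cite{Kis08}. Theorem \ref{t:intro-2} extends his formula to every $B_{\dR}^+$-representation. Breuil--Hellmann--Schraen \cite[\S3.5]{BHS} prove that the analogous map on trianguline deformations is formally smooth for generic parameters. Wu \cite{Wu} proves flatness in rank two over $\Qp$ under additional hypotheses. That $\cX_{\rb}$ is itself a local complete intersection, and the list of its components, are due to B\"ockle--Iyengar--Pa\v{s}k\=unas \cite{BIP}. For $p\nmid2n$ they also obtain lifts with given regular integral weights, by global methods. To our knowledge, neither part of Theorem \ref{t:intro-1} was known in general.

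The strategy of bounding, by induction, the locus where the maps to a simple object jump, and of deducing the existence of lifts, is due to Emerton--Gee \cite[\S5.5, Chapter 6]{EG}. They implement it on their moduli stack in order to construct crystalline lifts. Our passage from \'etale to arbitrary $(\varphi,\Gamma)$-modules uses an argument of Liu \cite[\S4]{Liu}.

\subsection{Structure of the article}
After recollections in \S\ref{s:notation}, we construct versal families and very general points in \S\ref{s:charts}. The quadratic estimate is proved in \S\ref{s:framed} and applied to flatness in \S\ref{s:flat}. In \S\ref{s:lifts} we prove its analogue in characteristic $p$, the lifting theorem and surjectivity.

\section{Notation and recollections}\label{s:notation}

\subsection{Setup}
Let $L/\Qp$ be a finite extension containing the images of all $d$ embeddings $\tau$ of $K$. Let $\cO$ be its ring of integers, $\varpi$ a uniformiser and $\F$ the residue field. The letter $E$ denotes a finite extension of $L$ inside $\Lb$. An object over $\Lb$ is one defined over some $E$, which we enlarge freely. Points of rigid spaces over $L$ are $\Lb$-points.

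For $\rb:G_K\to\GL_n(\F)$, let $R^\square_{\rb}$ be the framed deformation ring over $\cO$ and $\cX_{\rb}=(\Spf R^\square_{\rb})^{\rig}$. We write $\Hom$, $\End$ for equivariant maps and $\iHom$, $\iEnd$ for internal Homs. For a finite-dimensional $E$-vector space $T$, let $E[T]=E\oplus T^\vee$ with $(T^\vee)^2=0$. A subspace of $T$ defines a quotient of $E[T]$.

\subsection{$(\varphi,\Gamma)$-modules}\label{ss:phigamma}
Let $A$ be an affinoid $L$-algebra. A \emph{module over $A$} will always mean a $(\varphi,\Gamma_K)$-module of constant rank over the relative Robba ring $\cR_A$, as in \cite{KPX}. Families of Galois representations give modules via $D_{\rig}$ \cite{BC08}, \cite[\S2.2]{KPX}.

\begin{theorem}[{\cite{Liu}, \cite[\S4.4]{KPX}}]\label{t:KPX}
The cohomology of a module $D$ over $A$ is computed by a perfect complex in degrees $[0,2]$, compatibly with base change. If $A=E$, its Euler characteristic is $-d\rk D$, and $H^2(D)$ is dual to $\Hom(D,\cR_E(1))$.
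\end{theorem}

\begin{lemma}\label{l:rep}
Let $D$ be a module over $A$ and $k\geq1$. The functors $A'\mapsto H^0(D_{A'})$ and $A'\mapsto H^0(D_{A'}/t^k)$ on affinoid $A$-algebras are represented by affine $A$-schemes of finite type.
\end{lemma}
\begin{proof}
The complex for $D/t^k$ is the cone of the map between those for $t^kD$ and $D$. So both complexes are perfect and commute with base change. Their fibres have no cohomology in negative degrees. Hence either functor is the kernel of a map of vector bundles.
\end{proof}

The modules of rank one over $E$ are the $\cR_E(\delta)$ for continuous $\delta:K^\times\to E^\times$ \cite[\S6.2]{KPX}. Set $\deg\cR_E(\delta)=v_E(\delta(\varpi_K))\in\Z$ and $\deg D=\deg\det D$. A proper submodule of full rank has strictly larger degree. By Kedlaya's theorem \cite{Ked}, $D$ has a filtration with pure graded pieces of increasing slopes. Every non-zero submodule has slope at least that of the first step, and lies in the first step in case of equality. If $\deg D=0$ and no submodule has negative degree, then $D$ is \'etale. In that case $D$ and its deformations to Artinian rings come from Galois representations.

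\subsection{$B$-pairs and Sen operators}\label{ss:Bpairs}
Let $B_e=B_{\mathrm{cris}}^{\varphi=1}$ and let $A$ be a finite local $L$-algebra. By \cite{Ber,Nak09,Nak14}, there is an exact tensor equivalence $D\mapsto(X(D),W^+(D))$ from modules over $A$ to $B$-pairs. Here $X=X(D)$ is a finite free $B_e\otimes_{\Qp}A$-module with a continuous semilinear $G_K$-action, and $W^+(D)$ is a stable lattice in $X_{\dR}:=X\otimes_{B_e}B_{\dR}$. The module $t^kD$ corresponds to $(X,t^kW^+(D))$. We use the following standard facts.

\begin{enumerate}
\item[(B1)] Over $E$, the $B_e$-representations $X(D)$ form an abelian category, and $\Hom(X(D),X(D'))=\varinjlim_a\Hom(D,t^{-a}D')$. Moreover $B_e^\times=\Qp^\times$. See \cite[\S10.1]{FF} and \cite[\S1]{Ber}.
\item[(B2)] Over $E$, we have $\dim_E(X_{\dR})^{G_K}\leq d\rk X$, since $B_{\dR}$ is a field with invariants $K$.
\item[(B3)] We have $H^0(D/t^k)=(W^+(D)/t^k)^{G_K}$, compatibly with tensor products. See \cite[\S3]{Liu} and \cite[\S3]{Fon}.
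\item[(B4)] Extend each $\tau$ to an embedding $K(\mu_{p^\infty})\to\Lb$. Base change of the Sen module of $U=W^+(D)/t$ along it gives a free $A\otimes_L\Lb$-module with an endomorphism $\theta_\tau$. For $D$ over $\Lb$, the groups $H^0(G_K,U)$ and $H^1(G_K,U)$ are the kernel and cokernel of $\bigoplus_\tau\theta_\tau$, and the higher groups vanish. See \cite{Sen80,Fon}.
\end{enumerate}
Let $W^+=W^+(D)$ with $D$ over $E$. Applying (B4) to the $t$-adic filtration gives:
\begin{enumerate}
\item[(B5)] If $k$ exceeds the absolute value of each integer eigenvalue of the $\theta_\tau$, then $t^kW^+$ has no Galois cohomology. Consequently $H^0(G_K,W^+)$ and $H^1(G_K,W^+)$ have the same finite dimension, and $H^2(G_K,W^+)=0$.
\end{enumerate}

\subsection{Deformation rings}\label{ss:hulls}
Let $D$ be a module over $E$. By Schlessinger's criterion, the deformations of $D$ and of $W^+=W^+(D)$ to Artinian local $E$-algebras with residue field $E$ have hulls $R_D$ and $S_D$. Their tangent spaces are $H^1(\iEnd D)$ and $H^1(G_K,\iEnd W^+)$. Obstructions for $D$ lie in $H^2(\iEnd D)$, see \cite[\S2]{Nak14}. So a minimal presentation of $R_D$ has at most $\dim H^2(\iEnd D)$ relations. Versality gives a map $S_D\to R_D$, and our results hold for any choice of it.

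\section{Versal families and very general points}\label{s:charts}

In this section we show that all modules occur in countably many versal families. By Baire's theorem, this will allow us to deform any finite configuration of modules along a given family.

\subsection{Charts}
Let $\cD$ be a module over an affinoid $Y$. For a point $y$, let $N_y$ be the vector space of pairs consisting of $v\in T_yY$ and a trivialisation of the first-order deformation $v^*\cD$. There is an exact sequence
\begin{equation}\label{eq:N}
0\to\End(\cD_y)\to N_y\to T_yY\to H^1(\iEnd\cD_y).
\end{equation}

\begin{definition}
We call $(Y,\cD)$ a \emph{chart of relative dimension $\nu$} if at every point $y$, the completion of $Y$ is formally smooth over the groupoid of deformations of $\cD_y$, and $\dim N_y=\nu$.
\end{definition}

\begin{example}\label{e:galois}
The completion of $\cX_{\rb}$ at $\rho$ represents the framed deformations of $\rho$ \cite[\S2.3]{Kis09}. So any affinoid open of $\cX_{\rb}$, with $D_{\rig}$ of the universal lift, is a chart of relative dimension $n^2$.
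\end{example}

\begin{prop}\label{p:charts}
There is a countable set of charts such that every module over $\Lb$ is a fibre of one of them.
\end{prop}

We obtain new charts from old ones by taking kernels. Let $(Y,\cE)$ be a chart over $E$ of rank $n+1$ and relative dimension $\nu$, and let $\delta:K^\times\to E^\times$. By Lemma \ref{l:rep}, there is a rigid space $H\to Y$ of maps $q:\cE\to\cR(\delta)$. Call a point $(y,q)$ \emph{good} if $q$ is surjective and its kernel $D$ satisfies $H^2(D(\delta^{-1}))=0$.

\begin{lemma}\label{l:kernel}
Every good point has an affinoid neighbourhood on which the kernel of the universal map $q$ is a chart of relative dimension $\nu+dn$.
\end{lemma}
\begin{proof}
Choose a closed annulus, close enough to the boundary, that contains a fundamental domain for $\varphi$. On its product with an affinoid neighbourhood of the point, the cokernel of $q$ is coherent and its support misses the given fibre. By quasi-compactness, it vanishes after shrinking the neighbourhood. Applying $\varphi$, we see that $q$ is then surjective, so that its kernel $\cD$ is a module. By Theorem \ref{t:KPX}, we can shrink further until all points are good.

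Let $A\to A'$ be a surjection of Artinian rings. Suppose given an $A'$-valued point centred at a good point, and a lift $D_A$ of $\cD_{A'}$. By the vanishing of $H^2$, the class of $\cE_{A'}$ in $H^1(\cD_{A'}(\delta^{-1}))$ lifts to $H^1(D_A(\delta^{-1}))$. As $Y$ is a chart, the resulting extension comes from a lift of the given point. This proves formal smoothness.

Finally, let $N'$ be the space $N$ for $\cD$ at a good point $(y,q)$. An element of $N'$ defines a first-order variation of the extension class of $\cR(\delta)$ by $D$. This variation vanishes exactly when the element is induced by a trivialisation of the deformation of $\cE_y$. We obtain an exact sequence
\[
0\to H^0(D(\delta^{-1}))\to N_y\to N'\to H^1(D(\delta^{-1}))\to0,
\]
where surjectivity holds because $Y$ is a chart. The Euler characteristic formula gives $\dim N'=\nu+dn$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:charts}]
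Let $\Xi$ be the countable set of unramified characters whose value on $\varpi_K$ is an algebraic number. Begin with countable affinoid covers of the countably many $\cX_{\rb}$, of all ranks. Close this set under finite extension of scalars, twisting by $\Xi$, and Lemma \ref{l:kernel} for $\delta\in\Xi$. In the last operation, countably many neighbourhoods cover all good points, because each $H(E)$ is second countable and there are countably many $E$. We thus get a countable set.

Let $D$ be a module over $E$. After a twist, it has no submodule of negative degree. Following Liu, we argue by induction on $\deg D$. If $\deg D=0$, then $D$ is \'etale and we are done. Otherwise let $D_0\subsetneq D$ be the part of slope $0$, possibly zero. Choose $\delta\in\Xi$ over $E$ of degree $-1$ with
\[
H^2(D(\delta^{-1}))=H^2(D_0(\delta^{-1}))=0.
\]
By duality, it suffices that $X(\cR(\delta))(1)$ is not a constituent of $X(D)$, which excludes only finitely many $\delta$.

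The group $H^1((D/D_0)(\delta^{-1}))$ is non-zero, and $H^1(D(\delta^{-1}))$ surjects onto it. So there is an extension $D_1$ of $\cR(\delta)$ by $D$ that does not split modulo $D_0$. Suppose $P\subseteq D_1$ has negative degree. Then $P$ surjects onto $\cR(\delta)$ and $\deg(P\cap D)=0$. Hence $P\cap D\subseteq D_0$, and $P$ splits the extension modulo $D_0$, a contradiction. Since $\deg D_1=\deg D-1$, the module $D_1$ occurs in one of our charts by induction. Then so does $D$.
\end{proof}

\subsection{Very general points}

\begin{definition}
A \emph{diagram} over $A$ consists of finitely many modules $D_0,\dots,D_N$ over $A$, finitely many maps $D_i\to t^{-a}D_j(b)$ with $a,b\in\Z$, and a list of pairs of these maps whose composite, formed after the evident twist, is zero. The ranks, indices, twists and the list constitute its \emph{shape}. A deformation of a diagram is required to have the same shape.
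\end{definition}

\begin{lemma}\label{l:general}
Let $Z$ be a closed polydisc over $E$ and $\cD$ a module over $Z$. There is $z\in Z(E)$ with the following property. Set $T=T_zZ\otimes_E\Lb$. Then every diagram over $\Lb$ with $D_0=\cD_z$ has a deformation to $\Lb[T]$ in which $D_0$ deforms to the pullback of $\cD$.
\end{lemma}
\begin{proof}
Fix a shape and charts $Y_1,\dots,Y_N$ from Proposition \ref{p:charts}. Consider the diagrams of this shape in which $D_0$ is pulled back from $Z$ and $D_i$ from $Y_i$. By Lemma \ref{l:rep}, they are parametrised by a rigid space $H\to Z\times\prod_iY_i$, which is a countable union of affinoids. There are countably many such $H$. Every diagram with $D_0=\cD_z$ is given by a point $h$ of one of them above $z$. If $T_hH\to T$ is surjective, any linear section gives the desired deformation.

Stratify each affinoid of each $H$ by finitely many smooth locally closed subspaces on which the differential of the map to $Z$ has constant rank. It suffices to find $z$ outside the images of the strata $H'$ of rank less than $\dim Z$. Let $E'/E$ be finite. By the constant rank theorem, each point of $H'(E')$ has a neighbourhood whose image lies in the zero set of a non-zero convergent power series on a small polydisc. Such a set is nowhere dense in $Z(E)$. Countably many of these neighbourhoods cover all $H'(E')$, so Baire's theorem provides $z$.
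\end{proof}

\section{Framed deformations of $B_e$-representations}\label{s:framed}

We now prove the quadratic estimate. Throughout this section, the coefficient field is $\Lb$. In particular, a simple $B_e$-representation has only scalar endomorphisms.

\subsection{The class of a framed deformation}
For a $B_e$-representation $X$, we set
\[
h(X):=(X_{\dR}/X)^{G_K}.
\]
This is a left exact functor of $X$. Let $\mathbf 1$ be the trivial $B_e$-representation.

\begin{lemma}\label{l:h}
We have $\dim h(X)=d\rk X+\dim\Hom(X,\mathbf 1(1))$. If $\beta$ is simple of rank $b$, then $\dim h(\iEnd\beta)=db^2$.
\end{lemma}
\begin{proof}
Write $X=X(D)$. After replacing $D$ by $t^kD$ for large $k$, we may assume by (B1), (B2) and (B5) that $W^+=W^+(D)$ has no Galois cohomology and that $\Hom(D,\cR(1))=\Hom(X,\mathbf 1(1))$. In particular, $H^0(D)=0$.

The group $H^1(D)$ classifies extensions of the trivial $B$-pair by $(X,W^+)$. In such an extension, $1$ has a unique invariant lift to the $B_{\dR}^+$-part. Subtracting it from any lift to the $B_e$-part gives a well-defined element of $h(X)$.

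Conversely, let $x\in X_{\dR}$ represent an element of $h(X)$. Then $X$ and $(x,1)$ span a stable $B_e$-structure of $X_{\dR}\oplus\mathbf 1_{\dR}$. The action on it is continuous, because $g\mapsto gx-x$ takes values in some $X\cap t^{-j}W^+$, whose topology is induced from $X_{\dR}$. Together with the split lattice, this defines an extension.

These constructions are mutually inverse, so $H^1(D)=h(X)$. The formula now follows from Theorem \ref{t:KPX}.

For the last claim, a non-zero map $\beta\to\beta(1)$ would be an isomorphism. Choose a field of definition $E$ and take determinants over $B_e$. We get $B_e\simeq B_e(N)$ for some $N>0$, which is impossible as $B_e^\times=\Qp^\times$.
\end{proof}

\begin{definition}
Let $\wt X$ be a deformation of $X$ to $\Lb[T]$. A \emph{framing} is an equivariant isomorphism $\iota:\wt X_{\dR}\to X_{\dR}\otimes\Lb[T]$ lifting the identity. Choose a linear, not necessarily equivariant isomorphism $j:X\otimes\Lb[T]\to\wt X$ lifting the identity, and write $\iota j=1+x$ with $x\in\iEnd X_{\dR}\otimes T^\vee$. Modulo $\iEnd X\otimes T^\vee$, the element $x$ is independent of $j$, and therefore $G_K$-invariant. We regard it as a linear map
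\[
\kappa:T\to h(\iEnd X).
\]
\end{definition}

We record two immediate properties. First, $\kappa$ vanishes on $T'\subseteq T$ if and only if $\iota$ identifies $\wt X$ with $X\otimes\Lb[T']$ over $\Lb[T']$. Second, if $\wt X$ is a trivial deformation, we can take $j$ equivariant, so that $\kappa$ takes values in $(\iEnd X_{\dR})^{G_K}/\End(X)$.

\subsection{The estimate}

\begin{prop}\label{p:estimate}
Let $D$ be a module of rank $n$ and $X=X(D)$.
\begin{enumerate}
\item There is a diagram containing $D$ such that for every $T$, every deformation of the diagram to $\Lb[T]$ and every framing of $\wt X$, we have $\rk\kappa\leq dn^2$.
\item Let $Q$ be a module with $X(Q)$ simple, let $\beta=X(Q)(b)$ for some $b\in\Z$, and let $r=\dim\Hom(X,\beta)$. There is a diagram containing $D$ and $Q$ such that for every deformation in which $X(Q)$ deforms trivially, and every framing of $\wt X$, we have $\rk\kappa\leq dn^2-c(r)$.
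\end{enumerate}
\end{prop}

The induction step rests on the following lemma.

\begin{lemma}\label{l:step}
Let $0\to X'\to X\to X''\to0$ be exact, with outer terms of ranks $m'$ and $m''$. Let $\wt X'\to\wt X\to\wt X''$ be a deformation to $\Lb[T]$ with zero composite, and let $\iota$ be a framing of $\wt X$. There is a subspace $T_1\subseteq T$ over which $\iota$ induces framings of $\wt X'$ and $\wt X''$, with classes $\kappa'$ and $\kappa''$, such that for $T_2=\ker\kappa''\subseteq T_1$ we have
\[
\rk\kappa\leq\rk\kappa''+\rk(\kappa'|_{T_2})+2dm'm''+\dim\Hom(X',X''(1)).
\]
\end{lemma}
\begin{proof}
The deformed sequence is a complex of flat $\Lb[T]$-modules with exact reduction, so it is exact. The composite
\[
\wt X'_{\dR}\to\wt X_{\dR}\xrightarrow{\iota}X_{\dR}\otimes\Lb[T]\to X''_{\dR}\otimes\Lb[T]
\]
vanishes modulo $T^\vee$. It therefore defines a map $T\to\iHom(X',X'')_{\dR}^{G_K}$. Its kernel $T_1$ has codimension at most $dm'm''$ by (B2), and over $T_1$ the framing respects the exact sequence.

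Let $\fp\subseteq\iEnd X$ be the endomorphisms preserving $X'$. Choosing $j$ compatible with the sequence, we see that $\kappa(T_1)\subseteq h(\fp)$, and that $\kappa'$, $\kappa''$ are the diagonal components of $\kappa|_{T_1}$. Since $h$ is left exact, $\kappa$ maps their common kernel into $h(\iHom(X'',X'))$. By Lemma \ref{l:h}, this space has dimension $dm'm''+\dim\Hom(X',X''(1))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:estimate}]
We prove both parts by induction on $n$, the case $n=0$ being trivial. By (B1), any finite set of maps between $B_e$-representations can be recorded in a diagram.

For (1), choose a simple quotient $X''$ of $X$, with kernel $X'$, and set $s=\dim\Hom(X',X''(1))$. Take the diagram that (2) provides for $X'$ and $X''(1)$. Add $D$, the two maps and the vanishing of their composite. We apply Lemma \ref{l:step}. By Lemma \ref{l:h}, $\rk\kappa''\leq dm''^2$. Over $T_2$ the deformation of $X''$ is trivial, so $\rk(\kappa'|_{T_2})\leq dm'^2-c(s)$ by induction. Hence
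\[
\rk\kappa\leq dn^2-c(s)+s\leq dn^2.
\]

Part (2) for $r=0$ follows from (1). If $r\geq1$, a basis of $\Hom(X,\beta)$ defines a map $X\to X'':=\beta^r$. It is surjective, as otherwise a non-zero map $\beta^r\to\beta$ would kill its image and give a linear relation. Let $X'$ be its kernel and $s=\dim\Hom(X',\beta(1))$. Take the diagram for $X'$ and $\beta(1)$. Add $D$, the inclusion of $X'$, the $r$ maps to $\beta$ and the vanishing of the composites.

By assumption, $X''$ deforms trivially. So $\kappa''$ takes values in $(\iEnd X''_{\dR})^{G_K}/\End(X'')$, and $\rk\kappa''\leq dm''^2-r^2$ by (B2). By induction, $\rk\kappa'\leq dm'^2-c(s)$. Lemma \ref{l:step} and \eqref{eq:c} now give
\[
\rk\kappa\leq dn^2-r^2-c(s)+rs\leq dn^2-c(r).\qedhere
\]
\end{proof}

\section{The flatness theorem}\label{s:flat}

We combine the two previous sections to prove Theorem \ref{t:intro-2}, and then pass to Sen operators.

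\subsection{Flatness over $S_D$}

\begin{theorem}\label{t:flat}
Let $D$ be a module of rank $n$ over $E$ and set $e=\dim\End(W^+(D))$. Then $S_D$ is a power series ring in $e$ variables and $S_D\to R_D$ is flat. The ring $R_D$ is a complete intersection of dimension $dn^2+\dim\End(D)$. The closed fibre is a complete intersection of codimension $e$ in it.
\end{theorem}
\begin{proof}
We may enlarge $E$. By Proposition \ref{p:charts}, we have $D=\cD_y$ for a chart $(Y,\cD)$ over $E$, of relative dimension $\nu$, and $y\in Y(E)$. Set $W^+=W^+(D)$ and choose $k\geq1$ as in (B5) for $\iEnd W^+$. Let $I\to Y$ be the space of isomorphisms between $\cD/t^k$ and the constant family $D/t^k$. Viewed as the space of pairs of mutually inverse maps, it is representable by Lemma \ref{l:rep}.

\begin{lemma}\label{l:dimI}
We have $\dim I\leq\nu+dn^2$.
\end{lemma}
\begin{proof}
Let $Z$ be a small polydisc that is open in the smooth locus of $I_{\mathrm{red}}$, over a finite extension of $E$. It suffices to bound $\dim Z$. Choose $z$ and $T$ as in Lemma \ref{l:general}, and let $\wt D$ be the resulting deformation of $\cD_z$ to $\Lb[T]$.

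By (B3), the map to $I$ trivialises the deformation $W^+(\wt D)/t^k$. As $\cD_z$ has the same Sen weights as $D$, the representation $t^k\iEnd W^+(\cD_z)$ has no cohomology. So the trivialisation lifts uniquely to $W^+(\wt D)$, and gives a framing of $X(\wt D)$. By our choice of $z$, the diagram of Proposition \ref{p:estimate}(1) deforms along with $\wt D$. Hence $\rk\kappa\leq dn^2$.

Along a vector in $\ker\kappa$, the framing trivialises both members of the $B$-pair, and hence the deformation of $\cD_z$. This defines a linear map $\ker\kappa\to N_{y'}$, where $y'\in Y$ is the image of $z$. It is injective, because a tangent vector of $I$ is determined by its image in $T_{y'}Y$ and the trivialisation modulo $t^k$. Thus $\dim T\leq\nu+dn^2$.
\end{proof}

Let $A$ be the completed local ring of $Y$ at $y$. It is a power series ring over $R_D$. By \S\ref{ss:hulls}, we can write
\[
A=E[[x_1,\dots,x_a]]/(f_1,\dots,f_b),\qquad a=\dim T_yY,\quad b=\dim H^2(\iEnd D).
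\]
The last map in \eqref{eq:N} is surjective, so Theorem \ref{t:KPX} gives $a-b=\nu+dn^2$. By (B5), $S_D$ is a quotient of $E[[s_1,\dots,s_e]]$. Set $\overline A=A/(s_1,\dots,s_e)$.

Over $\overline A$, the deformation of $W^+$ is trivial. Its trivialisations modulo $t^k$ thus form a trivial torsor under the formal group of automorphisms of $W^+/t^k$. This group is smooth of dimension $\dim\End(W^+/t^k)=e$. So the completed local ring of $I$ at $(y,\mathrm{id})$ has as a quotient a power series ring in $e$ variables over $\overline A$. By Lemma \ref{l:dimI},
\[
\dim\overline A\leq a-b-e.
\]
Therefore $f_1,\dots,f_b$ and lifts of $s_1,\dots,s_e$ form a regular sequence in $E[[x_1,\dots,x_a]]$. Hence $A$ and $\overline A$ are complete intersections of dimensions $a-b$ and $a-b-e$, and $A$ is flat over $E[[s_1,\dots,s_e]]$. A flat local map is injective, so $S_D=E[[s_1,\dots,s_e]]$. All statements descend to $R_D$, over which $A$ has relative dimension $\nu-\dim\End(D)$.
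\end{proof}

\subsection{Sen operators and Sen polynomials}
Let $G=\prod_\tau\GL_n$, with Lie algebra $\fg$, and let $(Y,\cD)$ be a chart of rank $n$. Its Sen module is finite projective over $\cO(Y)\otimes_{\Qp}K(\mu_{p^m})$ for some $m$. Locally on $Y$, after a finite extension of scalars, a choice of bases therefore gives a morphism $\theta=(\theta_\tau)_\tau:Y\to\fg$.

\begin{coro}\label{c:senflat}
The morphism $G\times Y\to\fg$, $(g,y)\mapsto g\theta(y)g^{-1}$, is flat.
\end{coro}
\begin{proof}
By equivariance, it suffices to consider the completion at $(1,y)$, and we may extend scalars to $\Lb$. Let $D=\cD_y$ and $W^+=W^+(D)$. Choosing bases of the Sen modules over $S_D$, we get a map from $\widehat G\times\Spf S_D$ to the completion of $\fg$ at $\theta(y)$. Up to an automorphism of the source given by a change of bases, our morphism is the composite of this map with the flat map of Theorem \ref{t:flat}.

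Since $S_D$ is formally smooth, it suffices to see that the former map is surjective on tangent spaces. Modulo the image of $\ad\theta(y)$, its differential is
\[
H^1(G_K,\iEnd W^+)\to H^1(G_K,\iEnd W^+/t)\simeq\operatorname{coker}(\ad\theta(y)),
\]
where the isomorphism is (B4). This is surjective because $H^2(G_K,t\,\iEnd W^+)=0$.
\end{proof}

\begin{coro}\label{c:weights}
On any chart, $\omega:Y\to\A$ is flat, and its fibres are local complete intersections of pure dimension $\nu+dn(n-1)$. In particular, every $R_D$ is flat over $\A$, and Theorem \ref{t:intro-1}(1) holds.
\end{coro}
\begin{proof}
The characteristic polynomial $\fg\to\A$ is flat. Hence so is $G\times Y\to\A$, and therefore $Y\to\A$. By the proof of Theorem \ref{t:flat}, $Y$ is a local complete intersection of dimension $\nu+dn^2$, while $\A$ is smooth of dimension $dn$. For $\cX_{\rb}$, use Example \ref{e:galois}.
\end{proof}

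\begin{coro}\label{c:strata}
Let $C\subseteq\fg$ be a $G$-orbit with closure $\overline C$. The locus in $\cX_{\rb}$ where $\theta\in\overline C$ is Zariski-closed, and is either empty or of pure codimension $dn^2-\dim C$. The points with $\theta\in C$ are Zariski-dense in it.
\end{coro}
\begin{proof}
Flat pullback preserves codimension and density of open subsets. Apply this to Corollary \ref{c:senflat} and its base change to $\overline C$.
\end{proof}

\begin{example}
Fix Hodge--Tate weights, and let $m_{\tau,w}$ be the multiplicity of $w$ at $\tau$. The corresponding semisimple orbit is smooth and closed. So the Hodge--Tate lifts of $\rb$ with these weights, if there are any, form a local complete intersection of pure codimension $\sum_{\tau,w}m_{\tau,w}^2$ in $\cX_{\rb}$.
\end{example}

\section{Lifts with prescribed Sen weights}\label{s:lifts}

It remains to prove Theorem \ref{t:intro-3} and to deduce surjectivity. We write $\lambda(u)$ for the unramified character sending Frobenius to $u$.

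\subsection{The estimate in characteristic $p$}
Let $B$ be a complete Noetherian local domain of characteristic $p$ with residue field $\F$, and let $F$ be its fraction field. By a \emph{representation} over $F$ we mean a finite-dimensional $F[G_K]$-module $V$ spanned by a stable finite $B$-submodule with continuous action. Cochains are continuous maps to such submodules. Local duality and the Euler characteristic formula over $B$ \cite[\S\S4.6, 5.2]{Nek} give
\begin{equation}\label{eq:Z1}
\dim_FZ^1(G_K,V)=(d+1)\dim V+\dim\Hom(V,F(1)).
\end{equation}

The space $\Der(F)$ of derivations of $F$ has dimension $\dim B$, since $[F:F^p]=p^{\dim B}$. Derivations are $B^p$-linear and $B$ is finite over $B^p$. So they map each finite $B$-submodule of $F$ continuously into another one. If $\rho$ is the matrix of $V$ in some basis, any $\partial\in\Der(F)$ thus defines a cocycle $\partial\rho\cdot\rho^{-1}\in Z^1(G_K,\iEnd V)$. A change of basis alters it by a coboundary.

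Assume that the constituents of $V$, with multiplicity, are $\ab_i\otimes\lambda(u_i)$ for $i\in J$. Here $\ab_i$ is absolutely irreducible of dimension $a_i$ over $\F$, and $u_i\in1+\fm_B$. Set $\gamma(V)=d\sum_{i<i'}a_ia_{i'}$.

\begin{definition}
For a subspace $T\subseteq\Der(F)$, let $Z(V,T)\subseteq Z^1(G_K,\iEnd V)\oplus F^J$ be spanned by the coboundaries and by the elements $(\partial\rho\cdot\rho^{-1},(\partial u_i)_i)$ for $\partial\in T$.
\end{definition}

We include the $\partial u_i$ because $u_i$ can be inseparable over the field generated by the matrix entries.

\begin{prop}\label{p:estimate-p}
Let $m=\dim V$.
\begin{enumerate}
\item We have $\dim Z(V,T)\leq m^2+\gamma(V)$.
\item Let $\beta=\ab\otimes\lambda(u)$ with $\ab$ absolutely irreducible over $\F$ and $u\in1+\fm_B$. Let $r=\dim\Hom(V,\beta)$. If $T$ kills $u$, then $\dim Z(V,T)\leq m^2+\gamma(V)-c(r)$.
\end{enumerate}
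\end{prop}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. We start with (2) for $r\geq1$. As before, there is an exact sequence $0\to V'\to V\to\beta^r\to0$. Let $m'$, $m''$ be the dimensions of the outer terms and $s=\dim\Hom(V',\beta(1))$.

If $\ab_i\otimes\lambda(u_i)\simeq\beta$, comparing determinants shows that $u_i/u$ is a root of unity in $1+\fm_B$, so $u_i=u$. Hence $T$ kills the $r$ parameters $u_i$ that do not belong to $V'$.

Choose a basis in which $\rho$ is block upper triangular, with lower block $(\ab\otimes\lambda(u))^{\oplus r}$. This block is killed by $T$. Let $Z_0\subseteq Z(V,T)$ be spanned by the elements coming from $T$ and by the coboundaries of block upper triangular matrices. It has codimension at most $m'm''$.

Forgetting the upper right block maps $Z_0$ to the direct sum of $Z(V',T)$ and the coboundaries of $\iEnd\beta^r$. The latter space has dimension $m''^2-r^2$. The kernel lies in $Z^1(G_K,\iHom(\beta^r,V'))$, which has dimension $(d+1)m'm''+rs$ by \eqref{eq:Z1}. By induction,
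\begin{align*}
\dim Z(V,T)&\leq m'm''+\big(m'^2+\gamma(V')-c(s)\big)+(m''^2-r^2)+(d+1)m'm''+rs\\
&=m^2+\gamma(V')+dm'm''-\big(c(s)-rs+r^2\big).
\end{align*}
As $\gamma(V')+dm'm''\leq\gamma(V)$, the claim follows from \eqref{eq:c}.

For (1), choose a simple quotient $\beta=\ab_i\otimes\lambda(u_i)$ of $V$. The derivations in $T$ that kill $u_i$ have codimension at most one, and the case just proved applies to them with $c(r)\geq1$. Finally, (2) for $r=0$ is (1).
\end{proof}

\subsection{The lifting theorem}

\begin{theorem}\label{t:lift}
Let $\rb:G_K\to\GL_n(\F)$ be block upper triangular with absolutely irreducible diagonal blocks $\ab_1,\dots,\ab_l$. Let $\alpha_i:G_K\to\GL_{a_i}(\cO)$ be lifts of the $\ab_i$, no two of which are unramified twists of each other over $\Lb$. Then some point of $\cX_{\rb}$ has a filtration with graded pieces $\alpha_1\otimes\lambda(u_1),\dots,\alpha_l\otimes\lambda(u_l)$, where $u_i\in1+\fm_{\Lb}$.
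\end{theorem}
\begin{proof}
Let $\rb_j$ be given by the first $j$ blocks, of dimension $n_j$, and set $\gamma_j=d\sum_{i<i'\leq j}a_ia_{i'}$. Let
\[
P_j=R^\square_{\rb_j}[[u_1-1,\dots,u_j-1]].
\]
Consider the points of $\Spec P_j$ at which the universal lift has, over an algebraic closure, a filtration with graded pieces $\alpha_i\otimes\lambda(u_i)$ for $i=1,\dots,j$. They form a closed set. Indeed, this set is the image of the closed subscheme of a flag scheme where the flag is stable and the graded pieces have the prescribed characteristic polynomials. Let $R_j$ be the corresponding reduced quotient of $P_j$. We show by induction that
\begin{equation}\label{eq:lower}
\dim(\Spf R_j)^{\rig}\geq n_j^2+\gamma_j.
\end{equation}
For $j=l$, the space is then non-empty, which is the theorem. For $j=0$ we have $R_0=\cO$.

Let $j\geq1$, $m=n_{j-1}$ and $a=a_j$. Let $Q$ be the quotient of $P_j$ that parametrises lifts
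\[
\rho=\begin{pmatrix}\rho'&*\\0&\alpha_j\otimes\lambda(u_j)\end{pmatrix}
\]
for which $(\rho',u_1,\dots,u_{j-1})$ is a point of $R_{j-1}$. Set $M=\iHom(\ab_j,\rb_{j-1})$. Over $R_{j-1}[[u_j-1]]$, this deformation problem has tangent space $Z^1(G_K,M)$ and obstructions in $H^2(G_K,M)$. So $Q$ has a presentation in which the number of variables exceeds the number of relations by at least $(d+1)am$. By induction, $\dim R_{j-1}\geq1+m^2+\gamma_{j-1}$. Hence
\[
\dim Q\geq N+1,\qquad\text{where } N:=1+m^2+\gamma_{j-1}+(d+1)am.
\]

\begin{lemma}
We have $\dim Q/\varpi\leq N$.
\end{lemma}
\begin{proof}
Let $B$ be a quotient domain of $Q/\varpi$, with fraction field $F$. Let $V'$ be the representation $\rho'$ over $F$. By Brauer--Nesbitt, its constituents are the $\ab_i\otimes\lambda(u_i)$ for $i<j$. Set $\beta=\ab_j\otimes\lambda(u_j)$ and $s=\dim\Hom(V',\beta(1))$.

Let $T\subseteq\Der(F)$ consist of the derivations that kill $u_j$, so that $\dim T\geq\dim B-1$. By Proposition \ref{p:estimate-p}(2), the map $T\to Z(V',T)$ has rank at most $m^2+\gamma_{j-1}-c(s)$. An element $\partial$ of its kernel kills $\rho'$ and all $u_i$. Since the entries of $\rho$ and the $u_i$ generate $B$ topologically, $\partial$ is determined by
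\[
\partial\rho\cdot\rho^{-1}\in Z^1(G_K,\iHom(\beta,V')).
\]
This space has dimension $(d+1)am+s$. Thus $\dim B\leq N-c(s)+s\leq N$.
\end{proof}

So a component of $\Spec Q$ of maximal dimension is not contained in the special fibre. Therefore $\mathcal Q:=(\Spf Q_{\mathrm{red}})^{\rig}$ has dimension at least $N$. Let $U$ be the rigid group of $n_j\times n_j$ matrices that reduce to the identity, and consider
\[
U\times\mathcal Q\to(\Spf R_j)^{\rig},\qquad (g,\rho,u)\mapsto(g\rho g^{-1},u).
\]
On a fibre of this map, $g$ determines $\rho$. By our assumption on the $\alpha_i$, the constituent $\alpha_j\otimes\lambda(u_j)$ occurs only once in $\rho$. The projection onto it is therefore unique up to a scalar. It follows that on a fibre, $g$ lies in a single coset of the group of block upper triangular matrices with scalar lower block. This group has dimension $m^2+am+1$. Hence
\[
\dim(\Spf R_j)^{\rig}\geq n_j^2+N-(m^2+am+1)=n_j^2+\gamma_{j-1}+dam=n_j^2+\gamma_j,
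\]
which is \eqref{eq:lower}.
\end{proof}

\begin{rem}
The filtration is forgotten at each step of the induction. Accordingly, the filtration on the lift need not reduce to the given one on $\rb$.
\end{rem}

\subsection{Surjectivity}
Let $\mu$ be the group of $p$-power roots of unity in $K$. By local class field theory, each $\rho\in\cX_{\rb}$ defines a character $(\det\rho)|_\mu$. By \cite{BIP}, the irreducible components of $\cX_{\rb}$ are the loci on which this character takes a given value. So Theorem \ref{t:intro-1}(2) amounts to the following.

\begin{theorem}\label{t:surj}
For any $\psi:\mu\to\Lb^\times$ and any $w\in\A(\Lb)$, there is $\rho\in\cX_{\rb}$ with $(\det\rho)|_\mu=\psi$ and $\omega(\rho)=w$. If $\rb$ is semisimple, we can arrange that all $\theta_\tau$ are semisimple.
\end{theorem}
\begin{proof}
After enlarging $L$, each constituent of $\rb$ is of the form $\ab_i=\Ind_{K_i}^K\overline\chi_i$, where $K_i/K$ is unramified of degree $a_i$. Lift $\overline\chi_i$ to a character $\chi_i$ of $K_i^\times$. We are free to choose $\chi_i$ on the principal units, which are the product of a finite group and $\Z_p^{da_i}$. The Sen weights of $\chi_i$ are the coefficients $w_\sigma$ in
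\[
\log\chi_i(x)=\textstyle\sum_{\sigma:K_i\to\Lb}w_\sigma\,\sigma(\log x).
\]
As $\log:1+\fm_{\Lb}\to\Lb$ is surjective, we can prescribe them arbitrarily by choosing the values of $\chi_i$ on a basis of $\Z_p^{da_i}$.

The operator $\theta_\tau$ of $\alpha_i=\Ind_{K_i}^K\chi_i$ is semisimple, with eigenvalues the $w_\sigma$ for $\sigma$ extending $\tau$. So we can arrange that $\bigoplus_i\alpha_i$ has Sen polynomial $w$. Since $(\det\alpha_i)|_\mu=\chi_i|_\mu$, we can use the finite factor to make its determinant on $\mu$ equal to $\psi$. This settles the semisimple case.

In general, multiply the $\chi_i$ by characters of finite order of $\Z_p^{da_i}$. This changes neither $w$ nor $\psi$. There are infinitely many such characters, so we can make the $\alpha_i$ pairwise non-isomorphic on inertia. Now apply Theorem \ref{t:lift}. The Sen polynomial is multiplicative in extensions, and unramified twists affect neither it nor the determinant on $\mu$.
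\end{proof}

\begin{coro}\label{c:operators}
Let $C\subseteq\fg$ be a $G$-orbit. If $C$ is regular or $\rb$ is semisimple, then every irreducible component of $\cX_{\rb}$ contains a point with $\theta\in C$.
\end{coro}
\begin{proof}
Let $w$ be the characteristic polynomial of $C$. The closure $\overline C$ contains the semisimple elements with polynomial $w$. If $C$ is regular, it contains all elements with polynomial $w$. In either case, Theorem \ref{t:surj} gives a point with $\theta\in\overline C$ on the given component. The components are open and closed, so we conclude by Corollary \ref{c:strata}.
\end{proof}

\begin{rem}\label{r:sharp}
Some assumption is needed here. Let $p>2$ and $K\neq\Qp$. Choose $\rb=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ such that the image of inertia under $x:G_K\to\F$ is not cyclic. By \cite{Sen80}, a lift with $\theta=0$ has finite image on inertia. A Sylow $p$-subgroup of this image is diagonalisable over $\Lb$, and hence cyclic modulo its scalars. These scalars reduce to the identity, so the image of inertia under $\rb$ would be cyclic. Thus the orbit $C=\{0\}$ does not occur on $\cX_{\rb}$.
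\end{rem}

\end{document}
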